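# Complete photonic band gaps exist at every dielectric contrast

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two distinct isotropic, lossless, non-magnetic dielectrics can be arranged periodically in $\mathbb R^3$ so that the Maxwell operator has a spectral gap. Thus a complete photonic band gap requires no minimal refractive index contrast. We deduce that there are continuous periodic permittivities, arbitrarily close to a constant, with infinitely many gaps. This disproves the Bethe–Sommerfeld conjecture for continuous media.

## 1. Introduction

Let $d\in\{2,3\}$. Fields are $\mathbb C^3$-valued functions on $\mathbb R^d$, with $\partial_3=0$ if $d=2$. A *medium* is a measurable $L\mathbb Z^d$-periodic field $\varepsilon$ of real symmetric $3\times3$ matrices that is bounded and uniformly positive. The magnetic permeability is always $1$. The Maxwell operator is
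$$M_\varepsilon=\operatorname{curl}\varepsilon^{-1}\operatorname{curl},$$
defined by its quadratic form on divergence-free fields.

A *Bloch field* satisfies $H(x+a)=e^{\mathrm i\kappa\cdot a}H(x)$ for some real $\kappa$ and all $a\in L\mathbb Z^d$. By Floquet theory [Ku], $\omega^2>0$ lies in $\sigma(M_\varepsilon)$ exactly when $M_\varepsilon H=\omega^2H$ has a nonzero Bloch solution. For $d=3$, a gap in $\sigma(M_\varepsilon)$ is a *complete photonic band gap*: it excludes all directions and polarizations.

### Previous work

Rigorous constructions of gaps have mostly used strong inhomogeneities. Figotin and Kuchment [FK] treated two-dimensional crystals of high contrast. Khrabustovskyi [Kh] obtained gaps near prescribed positions using perfectly conducting screens in the plane. In three dimensions, Filonov [Fi] obtained gaps with variable permittivity and permeability, and Cherednichenko and Cooper [CC] analysed a high-contrast limit.

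Real dielectrics have limited contrast, so a basic question is how much contrast a complete gap needs. Numerically, structures of diamond type [HCS] need a refractive index ratio of about $1.9$. The lowest value known to me is $1.547$, obtained numerically by Itin [It].

Maiwald et al. [Ma] gave a heuristic estimate predicting gaps at every contrast, with width quadratic in the contrast. They noted that in three dimensions the neglected polarization effects have the same order as the predicted gap. Their three-dimensional simulations did not show a complete gap.

A second question is whether the number of gaps is finite. This is the Maxwell version of the Bethe–Sommerfeld conjecture [Ku, Conjecture 7.8]. Vorobets [Vo] proved finiteness for a separable planar class. Ammari, Gao and Qiu [AGQ] constructed planar divergence-form operators with bounded measurable coefficients and infinitely many gaps, and announced a three-dimensional analogue. They conjectured that for *continuous* coefficients the spectrum contains a half-line, both for planar divergence-form operators and for the three-dimensional Maxwell operator.

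### Results

Unless stated otherwise, $c$ and $C$ denote positive absolute constants.

**Theorem 1.** *Let $0<\varepsilon_-<\varepsilon_+$ and $\delta=(\varepsilon_+-\varepsilon_-)/(\varepsilon_++\varepsilon_-)$. For every $\lambda>0$ there is a periodic scalar medium $\varepsilon:\mathbb R^3\to\{\varepsilon_-,\varepsilon_+\}$ such that*
$$\sigma(M_\varepsilon)\cap[\lambda(1-\gamma),\lambda(1+\gamma)]=\varnothing,\qquad \gamma=\frac{c\,\delta^4}{\log^C(e/\delta)}.$$
*Each phase consists of finitely many cubes per period cell.*

If anisotropy is allowed, we obtain the quadratic width predicted in [Ma], up to logarithms.

**Theorem 2.** *Let $d\in\{2,3\}$ and $0<\tau<1$. There is a smooth diagonal medium with $\|\varepsilon-I\|_\infty\le\tau$ and*
$$\sigma(M_\varepsilon)\cap[1-\gamma,1+\gamma]=\varnothing,\qquad \gamma=\frac{c\,\tau^2}{\log^C(e/\tau)}.$$

**Theorem 3.** *Each of the following classes contains an operator with infinitely many spectral gaps tending to infinity.*

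1. *$M_\varepsilon$ with $\varepsilon$ scalar, continuous, $\mathbb Z^3$-periodic and $|\varepsilon-1|\le\delta$, for any given $\delta\in(0,1)$.*
2. *$M_\varepsilon$ with $\mathbb Z^3$-periodic $\varepsilon$ taking any two given distinct positive values.*
3. *$-\operatorname{div}A\nabla$ on $\mathbb R^2$, with $A$ continuous, $\mathbb Z^2$-periodic, diagonal and positive definite.*

Parts 1 and 3 disprove both parts of the conjecture in [AGQ]. I do not claim that the exponents above are optimal, or that the crystals are of practical size. Finiteness of the number of gaps for smooth media is not decided here.

### Method

We use one-dimensional Schrödinger operators whose spectrum below $N$ consists of the bands $[n,n+\frac14]$. A sum of three such spectra misses $N-\frac18$. Sums of thin spectra were used to produce gaps for scalar operators by Damanik, Fillman and Gorodetski [DFG].

After rescaling, our gap has size $N^{-1}$, and the coefficients have amplitude about $N^{-1/2}$. The non-magnetic Maxwell system does not separate. The resulting errors are quadratic in the amplitude, so they are as large as the gap.

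Section 2 compares Maxwell's operator with a separable Witten Laplacian [Wi] and cancels the quadratic errors that depend on one variable. Sections 3–5 show that the remaining errors are small when the one-dimensional potentials are chosen at random from their isospectral torus. Section 6 passes to two isotropic phases by homogenization. Section 7 combines these crystals with the thin-layer induction of [AGQ].

## 2. From a separable operator to Maxwell's equations

Let $w_1,\dots,w_d$ be smooth real $L$-periodic functions, with $w_i$ regarded as a function of $x_i$. Put $w_3=0$ if $d=2$, and write $w=(w_1,w_2,w_3)$. Define
$$\mathsf R_i=I-2e_ie_i^T,\qquad V=\sum_iw_i'\mathsf R_i,\qquad \Gamma=\operatorname{diag}\big((w_1')^2,(w_2')^2,(w_3')^2\big),$$
$$\varepsilon_w=I+V+\Gamma-|w|^2I.$$
For a function $v$ of one variable, set
$$\mathcal S(v)=\sigma(-\partial^2+v^2+v')\cup\sigma(-\partial^2+v^2-v').$$

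**Proposition 4.** *There is $c_0>0$ with the following property. Let $0<g\le t\le\zeta\le\frac12$, and let $\Pi$ be the Fourier projection in $L^2(\mathbb R^d)$ onto $\{||\xi|-1|\le\zeta\}$. Suppose that*

* *(i) $|w_i|,|w_i'|,|w_i''|\le t$;*
* *(ii) $\operatorname{dist}\big(1,\mathcal S(w_1)+\dots+\mathcal S(w_d)\big)\ge g$;*
* *(iii) $\|\Pi\,w_i'w_j\,\Pi\|\le\beta$ for $i\ne j$;*
* *(iv) $\beta+t^3/\zeta\le c_0g$.*

*Then $1\notin\sigma(M_{\varepsilon_w+B})$ for every real symmetric $L\mathbb Z^d$-periodic $B$ with $\|B\|_\infty\le c_0g$.*

**Proof.** By (iv), $t^2\le c_0$. Put $\varepsilon=\varepsilon_w+B=I+O(t)$, and suppose $1\in\sigma(M_\varepsilon)$. Taking $E=\varepsilon^{-1}\operatorname{curl}H$ and normalizing, we get a Bloch field with
$$\operatorname{curl}\operatorname{curl}E=\varepsilon E,\qquad\|E\|=1,\qquad \|\operatorname{curl}E\|\le C.$$
Norms and inner products are over one cell. All fields and test functions below have the same quasimomentum as $E$.

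*Step 1: frequency localization.* Since $\operatorname{div}\varepsilon E=0$ and $\Delta=\nabla\operatorname{div}-\operatorname{curl}\operatorname{curl}$,
$$|\langle E,\nabla f\rangle|\le Ct\|\nabla f\|,\qquad|\langle E,(\Delta+1)Z\rangle|\le Ct\|Z\|_{H^2}.\tag{2.1}$$
Let $p$ be a Fourier multiplier with continuous symbol in $[0,1]$, equal to $1$ for $||\xi|-1|\le\zeta/2$ and to $0$ for $||\xi|-1|\ge\zeta$. Taking $Z=(\Delta+1)^{-1}(1-p)^2E$ gives
$$\|(1-p)E\|\le Ct/\zeta.\tag{2.2}$$

*Step 2: a test field.* Put $D_i=\partial_i+w_i$ and
$$\mathcal H_0=\sum_iD_i^*D_i,\qquad \mathcal H=-\Delta+|w|^2-V.$$
The operator $\mathcal H$ acts on the $j$-th component as $D_jD_j^*+\sum_{i\ne j}D_i^*D_i$. By (ii), the spectra of $\mathcal H_0$ and $\mathcal H$, and hence of their Bloch fibres, are at distance at least $g$ from $1$. With $D^*G=\sum_jD_j^*G_j=w\cdot G-\operatorname{div}G$, we have $D^*\mathcal H=\mathcal H_0D^*$.

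Set
$$X=(\nabla-w)\times\operatorname{curl}E=\varepsilon E-w\times\operatorname{curl}E,\qquad G=(\mathcal H-1)^{-1}X.$$
Then $\|X-E\|\le Ct$. The operators $\partial_i-w_i$ commute, so $D^*X=0$. Hence $(\mathcal H_0-1)D^*G=0$, and therefore
$$\operatorname{div}G=w\cdot G=:\psi.$$
The equation for $G$ also gives
$$\|G\|_{H^2}\le \frac Cg,\qquad\|(\Delta+1)G\|\le \frac{Ct}g,\qquad\|(1-p)G\|_{H^2}\le \frac{Ct}{g\zeta}.\tag{2.3}$$

Since $\operatorname{curl}\operatorname{curl}G=-\Delta G+\nabla\psi$,
$$(\operatorname{curl}\operatorname{curl}-\varepsilon)(G+\nabla\psi)=X-(\Gamma+B)G-(\varepsilon-I)\nabla\psi .$$
The left side is orthogonal to $E$. As $\|\nabla\psi\|\le Ct/g$, we obtain
$$1=\langle E,\Gamma G+V\nabla\psi\rangle+O\Big(t+\frac{\|B\|_\infty+t^3}{g}\Big).\tag{2.4}$$
Now expand $V\nabla\psi=\sum_{i,j}w_i'\mathsf R_i\nabla(w_jG_j)$.

*Step 3: the terms $i=j$.* With $\rho_i=w_i^2/2$, direct differentiation gives
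$$w_i'\mathsf R_i\nabla(w_iG_i)=-(w_i')^2G_ie_i+\nabla(\rho_i'G_i)-(\Delta+1)(\rho_iG_i)e_i+\rho_i(\Delta+1)G_i\,e_i .$$
The first terms, summed over $i$, cancel $\Gamma G$. By (2.1) and (2.3), each of the other terms pairs with $E$ to give $O(t^3/g)$.

*Step 4: the terms $i\ne j$.* With $b=w_i'w_j$, such a term equals
$$\mathsf R_i\big(b\nabla G_j+(\partial_jb)G_je_j\big).$$
By (2.2) and (2.3), replacing $E,G$ by $pE,pG$ changes its pairing with $E$ by $O(t^3/(g\zeta))$.

The fibres of $pbp$ depend continuously on the quasimomentum, so by (iii) each has norm at most $\beta$. Also $p(\partial_jb)p=[\partial_j,pbp]$ has norm at most $4\beta$. The remaining pairing is therefore $O(\beta/g)$.

Thus (2.4) gives $1\le C(\sqrt{c_0}+c_0)$, which is false for small $c_0$. ∎

## 3. Potentials with equally spaced bands

Let $N$ be a large integer, and set
$$I_j=(j-\tfrac34,j)\quad(1\le j\le N),\qquad \Sigma=[0,\infty)\setminus\bigcup_jI_j,\qquad R(z)=z\prod_{j=1}^N(z-j+\tfrac34)(z-j).$$
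Let $R_j$ be $R$ with its $j$-th pair of factors omitted. It is positive on $\overline{I_j}$.

For $\varphi\in\mathbb T^N=(\mathbb R/2\pi\mathbb Z)^N$ put
$$\mu_j=j-\tfrac38+\tfrac38\cos\varphi_j,\qquad F(z)=\prod_j(z-\mu_j),\qquad F_j(z)=\frac{F(z)}{z-\mu_j}.$$
Consider the Dubrovin flow and the associated potential:
$$\varphi_j'(x)=\Phi_j:=\frac{2\sqrt{R_j(\mu_j)}}{|F_j(\mu_j)|},\qquad u=\sum_j\big(2j-\tfrac34-2\mu_j\big).$$
We use the following classical facts of finite-gap theory ([Du]; [GH, Chapter 1]). For every trajectory,
$$\sigma(-\partial^2+u)=\Sigma,\qquad \tfrac12FF''-\tfrac14(F')^2+(z-u)F^2=R,\tag{3.1}$$
where primes denote $x$-derivatives.

The second identity says that $m_\pm=(F'/2\pm\mathrm i\sqrt R)/F$ solve $m'+m^2=u-z$. Taking $z=0$ gives
$$u=w'+w^2,\qquad w:=\sum_jc_j,\qquad c_j:=\frac{\mu_j'}{2\mu_j}=-\frac{3\Phi_j\sin\varphi_j}{16\mu_j}.\tag{3.2}$$
From now on, $w$ without a subscript denotes this scalar function.

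For $z\in\overline{I_j}$ we have
$$\frac{\sqrt{R_j(z)}}{|F_j(z)|}=\sqrt z\,\exp\sum_{i\ne j}q_i(z,\mu_i),\qquad q_i(z,\mu)=\log\frac{\sqrt{(z-i+\frac34)(z-i)}}{|z-\mu|}.\tag{3.3}$$
For $\mu\in\overline{I_i}$ and $i\neq j$,
$$|q_i|+|\partial_\mu q_i|\le \frac C{|i-j|},\qquad|\partial_zq_i|\le \frac C{|i-j|^2}.\tag{3.4}$$
So the ratio in (3.3) lies between $N^{-C}$ and $N^C$. As functions on $\mathbb T^N$, the quantities $\Phi_j$, $c_j$, $w$, $w'=u-w^2$ and $u'=-4\sum\mu_jc_j$ are bounded by $N^C$, together with their first derivatives.

### The Abel map

We recall the standard linearization of the flow, keeping track of $N$. Let $Y$ be the branch of $\sqrt{-R}$ on $\mathbb C\setminus\Sigma$ that is positive on $I_N$. Its sign is $(-1)^{N-j}$ on $I_j$ and $(-1)^N$ on the negative axis. For polynomials $P$ of degree less than $N$, put
$$\pi_j(P)=\frac1\pi\int_{I_j}\frac PY\,dz=\frac1{2\pi}\int_0^{2\pi}\frac{(-1)^{N-j}P(\mu_j)}{\sqrt{R_j(\mu_j)}}\,d\varphi_j .$$
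If $P$ is real and $\pi_j(P)=0$, then $P$ has a zero in $I_j$. Hence there is a unique real basis $P_1,\dots,P_N$ with $\pi_j(P_i)=\delta_{ij}$. Each $P_i$ has exactly one zero in every $I_j$ with $j\ne i$, and no other zero.

Define
$$J_{ij}(\varphi_j)=\frac{(-1)^{N-j}P_i(\mu_j)}{\sqrt{R_j(\mu_j)}},\qquad \mathcal A_i(\varphi)=\sum_j\int_0^{\varphi_j}J_{ij}.$$
The functions $\mathcal A_i-\varphi_i$ are periodic. Expanding $F_l=\sum_i\pi_i(F_l)P_i$ shows that $J$ is invertible, with
$$(J^{-1})_{li}=\tfrac12\Phi_l\,\pi_i(F_l).$$
These entries are bounded by $N^C$, by (3.3) and the inequality $|F_l|\le3|F_i|$ on $I_i$.

Thus $\mathcal A:\mathbb T^N\to\mathbb T^N$ is a local diffeomorphism homotopic to the identity. It is therefore an orientation-preserving diffeomorphism, and its inverse is $N^C$-Lipschitz. Along the flow, Lagrange interpolation gives
$$\frac{d\mathcal A_i}{dx}=2\sum_j\frac{P_i(\mu_j)}{F_j(\mu_j)}=\nu_i,$$
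where $\nu_i$ is twice the coefficient of $z^{N-1}$ in $P_i$.

Finally, set
$$h_i(z)=\frac1\pi\operatorname{Re}\int_0^z\frac{P_i}{Y}.$$
The periods around the bands are imaginary, and the integrand is $O(|z|^{-3/2})$ at infinity. So $h_i$ is bounded and continuous on $\mathbb C$, harmonic off $\Sigma$, and has a limit at infinity. On $\Sigma$ it equals $0$ to the left of $I_i$ and $1$ to the right. In particular, $0\le h_i\le1$.

**Lemma 5.** *The measure $dh_j$ is a probability measure on $I_j$. Moreover,*
$$\int_{I_j}|dh_i|\le C|i-j|^{-1/2}\quad(i\ne j),\qquad \nu_i\le2\sqrt i+C\log N .$$

**Proof.** The first assertion holds because $P_j$ has no zero in $I_j$.

Let $r=|i-j|\ge1$. Put $f(z)=h_i(j+z)$ if $j<i$, and $f(z)=1-h_i(j+z)$ if $j>i$. Then $0\le f\le1$, and $f$ is subharmonic in $|z|<r$. It vanishes on $[n,n+\frac14]$ for the integers $0\le n<r$.

Let $\varpi$ be the harmonic measure of the circle $|z|=r$ in the disc slit along $[0,r]$. Beurling's estimate [GM, Chapter III] gives
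$$\varpi(z)\le C(r-x)^{-1/2}\qquad(0\le x<r,\ |z-x|\le2).$$
For a constant $a>2$, put $K=\max_{0\le x\le r}f(x)\sqrt{r-x+a}$. By the maximum principle,
$$f(z)\le\varpi(z)+K\operatorname{Re}(r+a-z)^{-1/2}.\tag{3.5}$$

If $0\le x\le r-2$, then $f$ vanishes on a segment of length $\frac14$ within distance $1$ of $x$. Hence $f(x)\le q\max_{|z-x|=2}f$ for an absolute $q<1$. Combining this with (3.5), and using $f\le1$ for $x>r-2$, we get
$$K\le C_a+q\sqrt{a/(a-2)}\,K.$$
Fixing $a$ large gives $K\le C$. Then (3.5) gives $f\le Cr^{-1/2}$ on $[-1,0]$. Since $P_i$ changes sign only once in $I_j$, the bound on the variation follows.

Next, the behaviour of $P_i/Y$ at infinity gives $1-h_i(-s)\sim\nu_i/(\pi\sqrt s)$ as $s\to\infty$. The Poisson formula for $k\mapsto1-h_i(k^2)$ in the upper half-plane therefore yields
$$\nu_i=\int_0^N\frac{1-h_i(x)}{\sqrt x}\,dx\le2\sqrt i+C\sum_{j=i+1}^N\frac1{\sqrt{j(j-i)}}\le2\sqrt i+C\log N.\qquad∎$$

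## 4. A random point of the isospectral torus

Choose $\theta=\mathcal A(\varphi(0))$ uniformly in $\mathbb T^N$. The resulting process is stationary in $x$, and $\varphi$ has density $(2\pi)^{-N}\det J$.

This density depends only on $\mu=(\mu_j)$. Thus at each fixed $x$, **conditionally on $\mu$, the signs of the $c_j$ are independent and uniform**, while the $|c_j|$ are determined.

Write $X\prec a$ if for each fixed $D\ge1$ there is $C_D$ such that
$$\|X\|_{L^{D\log N}(\mathbb P)}\le(\log N)^{C_D}a$$
for all large $N$, uniformly in all other parameters. Such bounds can be added, multiplied and averaged. They survive maxima over $N^C$ indices, because $(N^C)^{1/\log N}$ is bounded. By discretization, if $a\ge N^{-C}$, they also survive suprema of $N^C$-Lipschitz families over bounded intervals.

**Lemma 6.** *We have $c_j\prec j^{-1/2}$.*

**Proof.** Column $j$ of $J$ depends only on $\varphi_j$. Hence for continuous functions $g_j$,
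$$\mathbb E\prod_jg_j(\mu_j)=\det\Big(\int_{I_j}g_j\,dh_i\Big)_{i,j}.$$
In particular, $\mu_j$ has law $dh_j$.

Suppose $f_j$ is real, $\mathbb Ef_j(\mu_j)=0$ and $|f_j|\le o_j\le1$. Take $g_j=e^{f_j}$. The diagonal entries then lie in $[1,1+o_j^2]$. By Lemma 5, the other entries are
$$\int_{I_j}(e^{f_j}-1)\,dh_i=O\big(o_j|i-j|^{-1/2}\big).$$
Hadamard's inequality, applied to the columns, gives
$$\mathbb E\exp\sum_jf_j(\mu_j)\le\exp\Big(C\log N\sum_jo_j^2\Big).\tag{4.1}$$

Let $n=\lceil\log^3N\rceil$ and $X_j=\sum_{|i-j|>n}q_i(j,\mu_i)$. By (3.3) and (3.4),
$$\big|\log(\Phi_j/\sqrt j)-X_j\big|\le C\log n.\tag{4.2}$$
For $p=D\log N$, apply (4.1) to $p(X_j-\mathbb EX_j)$, with $o_i=Cp/|i-j|$ for $|i-j|>n$ and $o_i=0$ otherwise. For large $N$ this gives
$$\|e^{X_j-\mathbb EX_j}\|_{L^p}\le\exp(Cp\log N/n)\le2.$$

The derivative of the periodic function $\mathcal A_j-\varphi_j$ along the flow has mean zero, so $\mathbb E\Phi_j=\nu_j$. By Jensen's inequality, (4.2) and Lemma 5,
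$$e^{\mathbb EX_j}\le n^C\nu_j/\sqrt j\le(\log N)^C.$$
Thus $\Phi_j\prec\sqrt j$, and (3.2) completes the proof. ∎

Put $k_j=\sqrt{\mu_j}$ and $\ell=1/\lceil N^{1/6}\rceil$. The next lemma shows that the odd part of $w'$ is locally a series with independent signs.

**Lemma 7.** *For $r=0,1,2$ we have $\sup_{|x|\le1}|w^{(r)}(x)|\prec N^{r/2}$. With $c_j,k_j$ evaluated at $x=0$,*
$$\sup_{|y|\le\ell}\Big|w'(y)-w'(-y)+4\sum_jc_jk_j\sin(2k_jy)\Big|\prec N^{5/12}.\tag{4.3}$$

**Proof.** *Size bounds.* Let $S(s)=\sum_jc_je^{\mathrm ik_js}$. The scalar Khintchine inequality, applied conditionally on $\mu$, and Lemma 6 give
$$\sup_{|x|\le1}|w|\prec1,\qquad\sup_{|x|\le1}|u'|\prec N,\qquad S_*:=\sup_{|s|\le2}|S|\prec1,\qquad\sup_{|s|\le2}|S''|\prec N.$$
On an interval of length at least $2h$,
$$\sup|f'|\le2h^{-1}\sup|f|+\tfrac h2\sup|f''|.\tag{4.4}$$
Write $M_r=\sup_{|x|\le1}|w^{(r)}|$. By (3.2), $M_2\le\sup|u'|+2M_0M_1$. Use (4.4) with $h=(\sqrt N+2M_0)^{-1}$ and absorb the term $hM_0M_1$. This gives $M_1\prec\sqrt N$, and then $M_2\prec N$.

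*A reflection identity.* Let $\mathsf c(x,z)$ and $\mathsf s(x,z)$ solve $-f''+uf=zf$, with Cauchy data $(1,0)$ and $(0,1)$ at $0$. Fix $y$, and consider the meromorphic function
$$T(z)=\mathsf c(y)\mathsf s(-y)+\mathsf s(y)\mathsf c(-y)-\mathsf s(y)\mathsf s(-y)\sum_j\frac{\mu_j'(0)}{z-\mu_j(0)}.$$
For large $|z|$, put $f_\pm(x)=\exp\int_0^xm_\pm=\mathsf c(x)+m_\pm(0)\mathsf s(x)$. Since $m_++m_-=F'/F$,
$$T=\frac{f_+(y)f_+(-y)-f_-(y)f_-(-y)}{m_+(0)-m_-(0)}.$$
The explicit formula for $m_\pm$ gives
$$m_\pm=\pm\mathrm i\sqrt z\,\Big(1-\frac u{2z}\Big)+O(|z|^{-1}),$$
uniformly in $x$ and $\arg z$, for fixed $N$. Hence $T=-U/(2z)+O(|z|^{-3/2})$, where $U=\int_0^y(u(x)-u(-x))\,dx$. Summing the residues of $T$ yields
$$U=4\sum_jc_j\,a(y,k_j)\,a(-y,k_j),\qquad a(y,k):=k\,\mathsf s(y,k^2).\tag{4.5}$$

*Linearization.* For $k>0$, let $Z=(a'-wa)/k+\mathrm ia$. By (3.2), $Z'=\mathrm ikZ-w\overline Z$ and $Z(0)=1$. Thus
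$$Z(y)=e^{\mathrm iky}-\int_0^ye^{\mathrm ik(y-x)}w(x)\overline{Z(x)}\,dx .$$
Iterating, for $|y|\le 1$ we get
$$a(y,k)=\sin ky+\int\sin(ks)\,d\alpha_y(s).$$
Here $\alpha_y$ is a real measure on $[-|y|,|y|]$ that is *independent of $k$* and has total variation at most $e^{M_0|y|}-1$.

If $M_0|y|\le1$, inserting this into (4.5) and summing over $j$ under the integrals gives
$$U=-4\sum_jc_j\sin^2(k_jy)+O(|y|M_0S_*).$$
On the other hand, (3.2) gives $U=w(y)+w(-y)-2w(0)+O(|y|M_0^2)$. Since $w(0)=\sum c_j$, the function
$$e(y)=w(y)+w(-y)-2\sum_jc_j\cos(2k_jy)$$
satisfies $|e(y)|\le C|y|M_0(M_0+S_*)$. This bound is trivial if $M_0|y|>1$.

So on $[-\ell,\ell]$ we have $\sup|e|\prec\ell$ and $\sup|e''|\prec N$. Applying (4.4) with $h=\sqrt{\ell/N}$ gives $\sup|e'|\prec\sqrt{\ell N}$, which is (4.3). ∎

## 5. Proof of Theorem 2

### Periodic profiles

The exact trajectories have the form $W(\theta+x\nu)$, where $W=w\circ\mathcal A^{-1}$. By Section 3, both $W$ and $\nu\cdot\nabla W$ are $N^C$-Lipschitz.

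Let $L_0=N^{C_1}$, with $C_1$ a large integer constant. Choose $\tilde\nu\in(2\pi/L_0)\mathbb Z^N$ with $|\tilde\nu-\nu|_\infty\le2\pi/L_0$. Fix a nonnegative $\chi\in C_c^\infty(-1,1)$ with $\sum_n\chi(x-n)=1$, and define
$$w_{[n]}(x)=W\big(\theta+n\tilde\nu+(x-n)\nu\big),\qquad v(x)=\sum_{n\in\mathbb Z}\chi(x-n)\,w_{[n]}(x).$$
The function $v$ is smooth and $L_0$-periodic. Each $w_{[n]}$ is an exact trajectory with the law studied in Section 4. If $C_1$ is large enough, then
$$|v-w_{[n]}|+|v'-w_{[n]}'|\le N^{-2}\qquad\text{for }|x-n|\le N^2.\tag{5.1}$$
By Lemma 7 and periodicity,
$$\|v^{(r)}\|_{L^\infty(\mathbb R)}\prec N^{r/2}\qquad(r=0,1,2).\tag{5.2}$$

Let $v_1,\dots,v_d$ be independent copies of $v$, and put $K=\sqrt{N-1/8}$.

**Lemma 8.** *For large $N$ and every realization, $\operatorname{dist}\big(K^2,\mathcal S(v_1)+\dots+\mathcal S(v_d)\big)\ge\frac1{10}$.*

**Proof.** The Dirac operator
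$$\mathcal D_v=\begin{pmatrix}0&-\partial-v\\ \partial-v&0\end{pmatrix}$$
satisfies $\sigma(\mathcal D_v^2)=\mathcal S(v)$. The two diagonal blocks of its square have the same nonzero spectrum. By (3.1) and (3.2), $\sigma(\mathcal D_{w_{[n]}})\subset\pm\sqrt\Sigma$.

Take a partition $\sum\eta_m^2=1$ with supports of diameter at most $N^2$ and $\sum(\eta_m')^2\le CN^{-4}$. On each support, compare $\mathcal D_v$ with some $\mathcal D_{w_{[n]}}$ using (5.1). Summing squares gives, for real $k$,
$$\operatorname{dist}(k,\pm\sqrt\Sigma)\,\|f\|\le\|(\mathcal D_v-k)f\|+CN^{-2}\|f\|.$$
So $\mathcal S(v)\cap[0,N]$ lies within $CN^{-3/2}$ of $\Sigma$. Every sum of at most three points of $\Sigma$ lies in $(\mathbb Z+[0,\frac34])\cup[N,\infty)$, and this set is at distance $\frac18$ from $K^2$. ∎

### The mixed terms

We use the noncommutative Khintchine inequality [LP, Bu]. For independent uniform signs $r_n$, operators $T_n$ in the Schatten class $\mathfrak S_p$, and $p\ge2$,
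$$\Big(\mathbb E\Big\|\sum r_nT_n\Big\|_{\mathfrak S_p}^p\Big)^{1/p}\le C\sqrt p\,\max\Big\{\Big\|\big(\textstyle\sum T_n^*T_n\big)^{1/2}\Big\|_{\mathfrak S_p},\Big\|\big(\sum T_nT_n^*\big)^{1/2}\Big\|_{\mathfrak S_p}\Big\}.\tag{5.3}$$

The next lemma gains a power of $N$ over the bound $N^{1/2}$ that follows from (5.2).

**Lemma 9.** *Let $\Pi$ be the Fourier projection onto $\{||\xi|-K|\le1/\ell\}$. For $i\ne j$,*
$$\|\Pi\,v_i'(x_i)v_j(x_j)\,\Pi\|\prec N^{5/12}.$$

**Proof.** *Localization.* Let $\tilde\Pi$ be the projection onto $\Omega=\{||\xi|-K|\le2/\ell\}$. Fix a real Schwartz function $\eta$ with $\eta\ge1$ on $[0,1]^d$ and Fourier support in the unit ball. For $Q=\ell(n+[0,1]^d)$, $n\in\mathbb Z^d$, put $\eta_Q(x)=\eta(x/\ell-n)$.

Then $\sum_Q\eta_Q^2\le C$, and multiplication by $\eta_Q$ maps the range of $\Pi$ into that of $\tilde\Pi$. Write $b=v_i'v_j$ as $\sum_Q\eta_Q(1_Q\eta_Q^{-2}b)\eta_Q$. Cauchy–Schwarz gives
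$$\|\Pi b\Pi\|\le C\max_Q\|\tilde\Pi\,1_Q\eta_Q^{-2}b\,\tilde\Pi\|.$$
By periodicity, the maximum is over $N^C$ cubes.

Condition on $v_j$, and recall that $\|v_j\|_\infty\prec1$. It suffices to prove
$$\|\tilde\Pi f\,v_i'(x_i)\tilde\Pi\|\prec N^{5/12}$$
uniformly over deterministic real $f$ with $|f|\le1$, supported in one cube $Q$.

*Reduction to a series with random signs.* Let $I$ be the projection of $Q$ on the $i$-th axis. By (5.1), we may replace $v_i$ on $I$ by a copy $w$ of the stationary process. For $x\in I$,
$$w'(x)=\frac1\ell\int_I\big(w'(x)-w'(2a-x)\big)\,da+\frac1\ell\int_Iw'(2a-x)\,da .$$
Integrating the last term shows that its supremum is $\prec\ell^{-1}$.

Apply (4.3) with base point $a$, and then Minkowski's inequality in $a$. It remains to estimate $\sum_nr_nT_n$ for fixed $a$ and each choice of $\pm$, where
$$T_n=|c_n|k_n\,\tilde\Pi f\,e^{\pm2\mathrm ik_n(x_i-a)}\tilde\Pi,\qquad r_n=\operatorname{sign}c_n.$$
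Here $c_n,k_n$ are evaluated at $a$. Given $\mu(a)$, the $r_n$ are independent uniform signs.

*The square functions.* We have
$$\sum_nT_n^*T_n=\tilde\Pi f\,m(-\mathrm i\nabla)\,f\tilde\Pi,\qquad m(\xi)=\sum_nc_n^2k_n^2\,1_\Omega(\xi\pm2k_ne_i).$$
The same formula holds for $\sum T_nT_n^*$, with the opposite sign.

A line meets $\Omega$ in at most two intervals, each of length at most $C\sqrt{K/\ell}\le CN^{1/3}$. Also $k_{n+1}-k_n\ge cN^{-1/2}$. Therefore
$$\|m\|_\infty\le CN^{5/6}\max_nc_n^2k_n^2\prec N^{5/6},$$
by Lemma 6.

The operator $f\tilde\Pi$ has norm at most $1$ and Hilbert–Schmidt norm at most $N^C$. Hence $\|f\tilde\Pi\|_{\mathfrak S_p}\le C$ for $p\ge\log N$. Each square function in (5.3) thus has norm at most $C\|m\|_\infty^{1/2}$, with the corresponding $m$. Applying (5.3) conditionally on $\mu(a)$ proves the lemma. ∎

### Conclusion of the proof

By Markov's inequality, for large $N$ some realization satisfies all the bounds in (5.2) and Lemma 9 with an extra factor $\Lambda=(\log N)^C$. Fix it and set
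$$w_i(x)=K^{-1}v_i(x/K).$$
Hypotheses (i)–(iii) of Proposition 4 hold with
$$g=\frac1{10N},\qquad t=C\Lambda N^{-1/2},\qquad\zeta=\frac1{K\ell}\asymp N^{-1/3},\qquad\beta=C\Lambda N^{-13/12}.$$
Since $t^3/\zeta\le C\Lambda^3N^{-7/6}$, hypothesis (iv) also holds for large $N$.

Apply the proposition with $B=(\omega^2-1)\varepsilon_w$. As $M_{\omega^2\varepsilon_w}=\omega^{-2}M_{\varepsilon_w}$, we get
$$\omega^2\notin\sigma(M_{\varepsilon_w})\qquad\text{whenever }|\omega^2-1|\le c_0g/2.$$
Also $\|\varepsilon_w-I\|_\infty\le C\Lambda N^{-1/2}$. Taking $N=\lceil C'\tau^{-2}\log^{C'}(e/\tau)\rceil$ with $C'$ large proves Theorem 2. ∎

## 6. Proof of Theorem 1

We use three standard facts from the Murat–Tartar theory of H-convergence [Al, Chapters 1–2]. They concern symmetric matrix fields on a cube, with fixed positive upper and lower bounds.

* **(H1)** H-convergence is metrizable and follows from $L^1$ convergence. It can be checked separately on the cubes of a finite partition.
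* **(H2)** Suppose $\varepsilon_n$ H-converges to $\varepsilon$, with $E_n\rightharpoonup E$ and $\varepsilon_nE_n\rightharpoonup D$ in $L^2$. If $\operatorname{curl}E_n$ and $\operatorname{div}\varepsilon_nE_n$ are bounded in $L^2$, then $D=\varepsilon E$. This is the div–curl lemma applied against the correctors.
* **(H3)** (Tartar's lamination formula.) Let $0<\vartheta<1$, $m_i\ge0$ and $\sum m_i=1$. The constant matrix $\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$ defined by
$$\frac{\vartheta}{\lambda_i-\varepsilon_-}=\frac1{\varepsilon_+-\varepsilon_-}+\frac{(1-\vartheta)m_i}{\varepsilon_-}$$
is an H-limit of scalar fields with values in $\{\varepsilon_-,\varepsilon_+\}$.

**Lemma 10.** *Let $\varepsilon_n,\varepsilon$ be media with a common period and common bounds. Suppose that on the period cell either $\varepsilon_n\to\varepsilon$ in $L^1$, or $d=3$ and $\varepsilon_n$ H-converges to $\varepsilon$. If a compact set $\mathcal K\subset(0,\infty)$ misses $\sigma(M_\varepsilon)$, then it misses $\sigma(M_{\varepsilon_n})$ for large $n$.*

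**Proof.** Otherwise, along a subsequence there are Bloch solutions $H_n$, normalized on the cell, with eigenvalues $\omega_n^2\to\omega^2\in\mathcal K$ and convergent quasimomenta.

They are divergence-free, so $\|\nabla H_n\|=\|\operatorname{curl}H_n\|$ is bounded. A further subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to a nonzero divergence-free Bloch field $H$.

We may assume that $E_n=\varepsilon_n^{-1}\operatorname{curl}H_n\rightharpoonup E$. Since $\operatorname{curl}E_n=\omega_n^2H_n$, we get $\operatorname{curl}E=\omega^2H$. Also $\varepsilon E=\operatorname{curl}H$, by bounded convergence in the first case and by (H2) in the second. Thus $\omega^2\in\sigma(M_\varepsilon)$, a contradiction. ∎

**Proof of Theorem 1.** By multiplying $\varepsilon$ by a constant and dilating, we may assume $\varepsilon_\pm=1\pm\delta$ and $\lambda=1$.

We claim that every diagonal matrix with $|\lambda_i-1|\le\delta^2/50$ has the form in (H3). Put
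$$x_i=\frac{2\delta}{\lambda_i-1+\delta},\qquad\bar x=\frac{x_1+x_2+x_3}3,\qquad r=\frac{2\delta}{1-\delta}.$$
Then $|x_i-2|\le4\delta/50$, and the equations in (H3) read $\vartheta x_i=1+(1-\vartheta)rm_i$. They are solved by
$$\frac{\vartheta}{1-\vartheta}=\frac{1+r/3}{\bar x-1},\qquad m_i=\frac13+\Big(\frac1r+\frac13\Big)\frac{x_i-\bar x}{\bar x-1}.$$
Here $0<\vartheta<1$, $\sum m_i=1$ and $|m_i-\frac13|\le16/50<\frac13$. This proves the claim.

Take the medium of Theorem 2 with $d=3$ and $\tau=\delta^2/50$. Approximate it on its cell by diagonal fields that are constant on small cubes and obey the same bound. By the claim and (H1), it is an H-limit of scalar fields with values $1\pm\delta$.

Measurable sets can be approximated in measure by finite unions of dyadic subcubes. So, again by (H1), we may take the phases to be such unions. Extend these fields periodically and apply Lemma 10 to the interval given by Theorem 2. ∎

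## 7. Proof of Theorem 3

The following step is a Maxwell version of the thin-layer insertion in [AGQ]. For $0<s\le\frac14$, let
$$\mathcal W(s)=\{x\in\mathbb R^d:\operatorname{dist}(x_i,\mathbb Z)<s\text{ for some }i\le d\}.$$
This is a neighbourhood of the faces of the unit cells.

**Lemma 11.** *Let $\varepsilon$ and $\varepsilon^\flat$ be $\mathbb Z^d$-periodic media, and suppose $\sigma(M_{\varepsilon^\flat})\cap[a^2,b^2]=\varnothing$, where $0<a<b$. Let $\varepsilon^{(n)}$ equal $\varepsilon^\flat(nx)$ in $\mathcal W(s)$ and $\varepsilon$ elsewhere. For all large integers $n$, some $\omega\in[na,nb]$ satisfies $\omega^2\notin\sigma(M_{\varepsilon^{(n)}})$.*

**Proof.** Constants here may depend on the data, but not on $n$, $\omega$ or the quasimomentum. Consider
$$\mathfrak M_\varepsilon(E,H)=(\mathrm i\varepsilon^{-1}\operatorname{curl}H,\,-\mathrm i\operatorname{curl}E)$$
on Bloch fields with fixed quasimomentum and no divergence constraint. It is self-adjoint for the squared norm $\langle\varepsilon E,E\rangle+\|H\|^2$. Its nonzero spectrum consists of the square roots, with both signs, of the nonzero eigenvalues of the corresponding fibre of $M_\varepsilon$. Its commutator with a smooth periodic function $\chi$ is multiplication by a matrix of size $O(|\nabla\chi|)$.

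Choose smooth periodic cutoffs $\chi_0,\dots,\chi_3$ supported in $\mathcal W(s)$. Require $\chi_0=1$ near the faces and $\chi_{k+1}=1$ on $\operatorname{supp}\chi_k$.

Suppose $\mathfrak M_{\varepsilon^{(n)}}U=\omega U$, with $\|U\|=1$ and $\omega\in[na,nb]$. The spectrum of $\mathfrak M_{\varepsilon^\flat(n\cdot)}$ is at distance at least $cn$ from $\omega$. The two media agree on $\operatorname{supp}\chi_k$, so
$$\|\chi_kU\|\le Cn^{-1}\|U\|_{L^2(\operatorname{supp}\chi_k)}.$$
Using this for $k=3,2,1$ gives $\|\chi_1U\|\le Cn^{-3}$.

The field $(1-\chi_0)U$ vanishes near the faces, so its restriction to one cell extends periodically. It has norm at least $\frac12$, and $\mathfrak M_{\varepsilon^{(n)}}-\omega$ maps it to a field of norm $O(n^{-3})$. Hence $\omega$ is within $Cn^{-3}$ of an eigenvalue of the *periodic* fibre.

By min–max comparison with the Laplacian, that fibre has at most $Cn^d$ eigenvalues in $(0,2nb]$. The set of spectral frequencies in $[na,nb]$ therefore has measure at most $C$. For large $n$, this is less than $n(b-a)$. ∎

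**Proof of Theorem 3.** *Part 1.* By Theorem 1 and dilation, for each $k\ge1$ there is a scalar $\mathbb Z^3$-periodic medium $\varepsilon_k^\flat$ with a gap and with $|\varepsilon_k^\flat-1|\le2^{-k}\delta$.

Start with $\varepsilon_0=1$ and $s_0=\frac14$. We construct smooth scalar media $\varepsilon_k$, widths $s_k\le s_{k-1}/2$ and frequencies $\omega_k\ge k$ such that:

* (a) $\varepsilon_k=\varepsilon_{k-1}$ outside $\mathcal W(s_{k-1})$, and $\|\varepsilon_k-\varepsilon_{k-1}\|_\infty\le2^{-k}\delta$;
* (b) $\varepsilon_k=1$ on $\mathcal W(s_k)$;
* (c) $\omega_k^2\notin\sigma(M_{\tilde\varepsilon})$ for every $\mathbb Z^3$-periodic $\tilde\varepsilon$ with $\|\tilde\varepsilon-1\|_\infty\le\delta$ that equals $\varepsilon_k$ outside $\mathcal W(s_k)$.

Given $\varepsilon_{k-1}$, insert $\varepsilon_k^\flat(nx)$ into $\mathcal W(s_{k-1})$. For large $n$, Lemma 11 provides $\omega_k\ge k$ with $\omega_k^2$ outside the spectrum.

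The change in the medium is bounded by $2^{-k}\delta$. Approximate this change in $L^1$ by a smooth periodic function with the same bound, supported in $\mathcal W(s_{k-1})$ and vanishing near the faces. By Lemma 10, a close enough approximation keeps $\omega_k^2$ outside the spectrum. This defines $\varepsilon_k$. For small $s_k$, property (b) holds, and (c) follows from Lemma 10 again.

By (a), the $\varepsilon_k$ converge uniformly to a continuous $\varepsilon$ with $|\varepsilon-1|\le\delta$. This limit equals $\varepsilon_k$ outside $\mathcal W(s_k)$. By (c), no $\omega_k^2$ belongs to $\sigma(M_\varepsilon)$. The spectrum is closed and unbounded, so it has infinitely many gaps tending to infinity.

*Part 2.* Run the same induction with background $\varepsilon_-$, bounds $\varepsilon_-\le\tilde\varepsilon\le\varepsilon_+$, and one fixed two-valued seed from Theorem 1. Instead of smoothing, reset the medium to $\varepsilon_-$ in a sufficiently thin neighbourhood of the faces. The sequence is eventually constant at every point off the faces. Its limit is two-valued, and (c) applies to it for every $k$.

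*Part 3.* Run the induction of Part 1 with $d=2$ and the diagonal seeds from Theorem 2. This gives a continuous diagonal medium $\varepsilon(x_1,x_2)$ and points $\omega_k^2\to\infty$ outside $\sigma(M_\varepsilon)$.

The fields $(0,0,h)$ form a reducing subspace. On it, $M_\varepsilon$ acts as $-\operatorname{div}A\nabla$ with $A=\operatorname{diag}(\varepsilon_{22}^{-1},\varepsilon_{11}^{-1})$. The spectrum of this operator is unbounded and misses every $\omega_k^2$. ∎
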